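\documentclass[letterpaper]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Local Statistics in the Gaseous Phase of Periodic Dimer Models}
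\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study dimer models with doubly periodic weights on domains of arbitrary shape, for a class of bipartite planar graphs that includes the square and hexagonal lattices. We prove that, wherever the limit shape has a gaseous slope, the local statistics converge to the gaseous Gibbs measure. This holds up to and including the boundary of a gaseous facet, and it settles the gaseous case of a prediction of Cohn-Kenyon-Propp and Kenyon-Okounkov-Sheffield. We also obtain a theorem of Aizenman-Higuchi type: a Gibbs measure whose height function deviates sublinearly from a gaseous plane is translation-invariant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}

Dimer models with periodic weights are among the few models of a random surface whose facets can be studied exactly. Kenyon-Okounkov-Sheffield \cite{KOS} showed that their translation-invariant Gibbs measures fall into three phases. Correlations decay polynomially in a \emph{liquid} phase and exponentially in a \emph{gaseous} one, while a \emph{frozen} phase has deterministic height differences over arbitrarily long distances. On a large domain the height function concentrates around a limit shape \cite{CKP,Ku}, in which the gaseous phases appear as flat facets.

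The limit shape is expected to determine the microscopic picture as well. Near any point, the dimers should be distributed according to the ergodic Gibbs measure whose slope is the gradient of the limit shape there. This prediction goes back to Conjecture 13.5 of Cohn-Kenyon-Propp \cite{CKP} and, for periodic weights, to \cite{KOS}.

To our knowledge, its gaseous case has been verified only on domains whose inverse Kasteleyn matrix has an exact formula. Chhita-Johansson \cite{CJ} and Duits-Kuijlaars \cite{DK} treated the two-periodic Aztec diamond, and the boundary of its gaseous facet was analyzed further in \cite{BCJ}. Berggren-Borodin \cite{BB} proved the prediction away from the arctic curves for Aztec diamonds with generic periodic weights, and Berggren-Borodin-George \cite{BBG} recently introduced a larger family of solvable domains.

The known methods for general boundary conditions are tied to the liquid phase. Aggarwal \cite{A2} proved the prediction for uniform lozenge tilings, which have no gaseous phase, using elliptic regularity and a coupling with non-intersecting random walks. Laslier \cite{La} showed that local limits of lozenge tilings survive bounded perturbations of the boundary height, using the divergence of the height fluctuations. At a gaseous slope, the surface tension has a conical singularity and the fluctuations are bounded.

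Nor does the exponential decay of correlations settle the matter. The boundary can force \emph{steps}, that is, level lines of the height function, to cross a facet. On a domain of size $N$, any $o(N)$ steps are invisible in the limit shape, and a single one changes the statistics near it. One must therefore show that no arrangement of steps can hold one of them near a prescribed point. For the interfaces of the planar Ising model, this is the theorem of Aizenman \cite{Ai} and Higuchi \cite{Hi}. For frozen dimer phases it is false (Remark \ref{frozen}). We prove it here for gaseous phases.

We take the idea of comparing with nearby translation-invariant states from the argument by which Aggarwal \cite[Section 6]{A1}, building on Bahadoran-Mountford \cite{BM}, derived the local statistics of the stochastic six-vertex model from its limit shape. A system of approximate density $\rho$ is compared there with the stationary systems of densities $\rho \pm \varepsilon$. Discrepancies between two systems can only disappear. Since the flux is strictly concave, different densities travel at different speeds, and this effect of order $N$ sweeps away the $o(N)$ errors left by the limit shape. What remains is an exact microscopic comparison, in which one lets $\varepsilon$ tend to $0$.

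Our comparison is between columns of the inverse Kasteleyn matrix. The two neighboring densities become a small circle of liquid slopes around the gaseous one. The discrepancies resemble local sign defects of the difference of two columns, and these can only be counted with one sign. Strict concavity has an analog in a strict inequality between the exponential growth rates of neighboring liquid phases. From these we deduce that a column for our domain never meets the corresponding liquid column, once both are lifted to a logarithmic covering. A winding number argument then traps it inside the loop formed by the liquid columns, and this loop shrinks to the gaseous column.

Counting sign changes of solutions to the Kasteleyn equation is an established tool in the theory of T-graphs and t-embeddings \cite{KS,KLRR,CLR,Ga}. In particular, Lemma \ref{waves} is a strict form of the convexity of periodic t-embeddings found in \cite{KLRR}. The principle that an orientation-preserving map of degree one is injective is familiar from the Rad\'o-Kneser-Choquet theorem.

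\subsection{The Model}

Let $\cG$ be a connected bipartite planar graph with black vertices $B$ and white vertices $W$, drawn with straight edges so that each face is a simple polygon. We assume that $\cG$, its coloring, and its edge weights $\nu > 0$ are invariant under $\Z^2$, with finite quotient. Let $\cG_n = \cG / n\Z^2$, with vertex classes $B_n$ and $W_n$. The following nondegeneracy condition is in force throughout.

\begin{assumption}
\label{brace}
For all large $n$ we have $|B_n| = |W_n|$, and every nonempty $S \subseteq W_n$ has at least $\min \{ |S| + 2, |B_n| \}$ neighbors in $\cG_n$.
\end{assumption}

By taking complements, one sees that the condition is symmetric in the two colors. It holds for the square and hexagonal lattices, with any periods and any weights. Indeed, let $\Delta \in \{3, 4\}$ be the degree. If $S$ has at most $|S| + 1$ neighbors, then at most $\Delta$ edges leave the union of $S$ and its neighbors. On a large torus the complement of this union then has at most one vertex, and that vertex is white.

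A \emph{dimer cover} of a graph is a perfect matching. On a finite graph, the \emph{Boltzmann measure} gives a cover $M$ probability proportional to $\prod_{e \in M} \nu(e)$. Let $D_r$ be the disk of radius $r$ about the origin. A random matching $M$ that covers the vertices of $D_r$ is \emph{Gibbs in $D_r$} if, given its edges not contained in $D_r$, it has the Boltzmann law on the remaining vertices of $D_r$. A \emph{Gibbs measure} is the law of a cover of $\cG$ that is Gibbs in every disk.

A \emph{unit flow} is a real function $\omega$ on edges with sum $1$ at each vertex; the indicator of a cover is an example. Fix a periodic cover $\omega_0$. The \emph{height function} $h_\omega$ is defined on faces, up to a constant, by letting it increase by $\omega(e) - \omega_0(e)$ when $e$ is crossed with its white end on the left. If $\omega$ is periodic, then $h_\omega(x) = q \cdot x + O(1)$ for some $q \in \R^2$, its \emph{slope}. The slopes of nonnegative periodic unit flows form the \emph{Newton polygon}, whose interior we denote by $\cN$. We write $\osc_r(M; p)$ for the oscillation of $h_M(x) - p \cdot x$ over $D_r$.

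\subsection{Translation-Invariant Gibbs Measures}

For each $q \in \cN$ there is a unique ergodic Gibbs measure $\mu_q$ of slope $q$ \cite{Sh,KOS}. The slopes in $\cL = \cN \setminus \Z^2$ are liquid. A slope $p \in \cN \cap \Z^2$ is \emph{gaseous} if the subdifferential of the surface tension at $p$ has nonempty interior. Equivalently, $p$ corresponds to a bounded component of the complement of the amoeba of the spectral curve. Formulas for these measures are recalled in Section \ref{Kasteleyn}.

\subsection{Results}

Random matchings \emph{converge locally} if their restrictions to each finite set of edges converge in law. Our main result says that a gaseous phase is stable under every sublinear perturbation of the boundary height.

\begin{thm}
\label{stability}
Let $p$ be a gaseous slope and let $r_n \to \infty$. Suppose that $M_n$ is Gibbs in $D_{r_n}$, and that $r_n^{-1} \osc_{r_n}(M_n; p) \to 0$ in probability. Then $M_n$ converges locally to $\mu_p$.
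\end{thm}

For simply connected domains with convergent boundary heights, the rescaled height function converges uniformly in probability to a limit shape \cite{CKP,Ku}. We need this convergence only near one point, and so we take it as our hypothesis.

\begin{thm}
\label{local}
Let $M_N$ have the Boltzmann law on a finite induced subgraph $\Lambda_N \subset \cG$. Let $U$ be a disk centered at $x \in \R^2$ with $\cG \cap NU \subset \Lambda_N$ for large $N$. Suppose that $N^{-1} h_{M_N}(N \, \cdot)$, with suitable additive constants, converges uniformly on $U$ in probability to a deterministic function $H$. Assume that $H$ is differentiable at $x$ and that $p = \nabla H(x)$ is gaseous. Then, for any $x_N \in \Z^2$ with $x_N / N \to x$, the translates $M_N - x_N$ converge locally to $\mu_p$.
\end{thm}

\begin{proof}
If $\delta_N \to 0$ sufficiently slowly, then Theorem \ref{stability} applies to $M_N - x_N$ with $r_N = \delta_N N$.
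\end{proof}

The point $x$ need not be interior to a facet. Limit shapes are continuously differentiable across the liquid-gas boundary \cite{DS}, so the theorem also covers this boundary, together with its cusps. Applying Theorem \ref{stability} to a single measure gives the following statement. It rules out Gibbs measures with finitely many steps, or with infinitely many steps of zero density.

\begin{cor}
Let $p$ be gaseous, and let $\mu$ be a Gibbs measure, not assumed to be translation-invariant. If $r^{-1} \osc_r(M; p) \to 0$ in $\mu$-probability along some sequence $r \to \infty$, then $\mu = \mu_p$.
\end{cor}

\begin{rem}
\label{frozen}
This fails for frozen slopes. On the hexagonal lattice, take the cover by all edges of the first direction, and switch it along one infinite zigzag path formed by the first two directions. The result has a single step. It admits no finite rearrangement, so the point mass on it is a Gibbs measure.
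\end{rem}

Section \ref{Patterns} sets up sign patterns and an argument principle for them, and Section \ref{Comparison} contains the comparison lemmas. In Section \ref{Reduction} we reduce Theorem \ref{stability} to a deterministic statement, Proposition \ref{key}, which is proven in Section \ref{ProofKey}. The argument uses compactness and gives no rate of convergence.

\section{Sign Patterns}
\label{Patterns}

After recalling the facts we need from \cite{KOS}, we introduce sign patterns and describe those of the plane waves attached to liquid slopes.

\subsection{The Kasteleyn Matrix}
\label{Kasteleyn}

Set $K(w, b) = \pm \nu(wb)$ on edges and $K(w, b) = 0$ otherwise. The signs are periodic, and their product around a face with $2j$ sides is $(-1)^{j + 1}$. For $f : B \to \C$, write $Kf(w) = \sum_b K(w, b) f(b)$. Suppose that $\Gamma \subset \cG$ consists of a simple cycle and everything inside it, and that it has a cover. Then the restriction $K_\Gamma$ is invertible, and by \cite{Ke} the Boltzmann measure satisfies
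\begin{equation}
\label{det}
\mathbb{P} [ w_1 b_1, \ldots, w_j b_j \in M ] = \det \big[ A(b_i, w_{i'}) \big]_{i, i' = 1}^j \prod_{i = 1}^j K(w_i, b_i),
\end{equation}
with $A = K_\Gamma^{-1}$.

A function $F$ has \emph{wave vector} $k \in \C^2 / 2\pi\Z^2$ if $F(b + x) = e^{i k \cdot x} F(b)$ for $x \in \Z^2$. On such functions $K$ acts as a finite matrix $K(k)$, with determinant $P(k)$. For $\beta \in \R^2$, let $\mathbb{T}_\beta$ be the torus $\{ \im k = -\beta \}$. For $b, w$ in a fundamental domain, set
\[
A^\beta(b + x, w) = \frac{1}{4\pi^2} \int_{\mathbb{T}_\beta} K(k)^{-1}(b, w) \, e^{i k \cdot x} \, dk,
\]
and extend $A^\beta$ periodically. It is a two-sided inverse of $K$. Let $\cO_q \subset \R^2$ be the set of magnetic fields $\beta$ conjugate to $q \in \cN$. Up to a fixed linear isometry, it is the subdifferential at $q$ of the convex surface tension.

\begin{prop}[{\cite[Sections 3--5]{KOS}}]
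\label{kos}
The following statements hold.
\begin{enumerate}
\item For $q \in \cL$ we have $\cO_q = \{ \beta(q) \}$, and $q \mapsto \beta(q)$ is a homeomorphism onto an open set. On $\mathbb{T}_{\beta(q)}$, the function $P$ has exactly two zeros, $k$ and $-\bar{k}$. At each, $\partial_1 P$ and $\partial_2 P$ are linearly independent over $\R$.
\item Let $p$ be gaseous. Then $P$ has no zero on $\mathbb{T}_\beta$ for $\beta$ interior to $\cO_p$. For $\beta \in \partial \cO_p$ it has one zero, at which $\nabla P \ne 0$.
\item The measure $\mu_q$ satisfies \eqref{det} with $A = A^\beta$. Here $\beta = \beta(q)$ if $q \in \cL$, and $\beta$ is any interior point of $\cO_q$ if $q$ is gaseous.
\item In case (1), let $F$ span the solutions of $KF = 0$ with wave vector $k$, and put $\ell(x) = x_1 \partial_2 P(k) - x_2 \partial_1 P(k)$. There is a nonzero $G$ with $GK = 0$ and wave vector $-k$ such that, for fixed $w$,
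\begin{equation}
\label{asymptotics}
A^{\beta(q)}(b, w) = \re \frac{F(b) G(w)}{\ell(b)} + O \bigg( \frac{|F(b)|}{|b|^2} \bigg).
\end{equation}
\end{enumerate}
\end{prop}

The expansion \eqref{asymptotics} comes from linearizing $P$ at its two zeros, and it is locally uniform in $q \in \cL$.

\begin{lem}
\label{continuity}
The entries of $A^{\beta(q)}$ are continuous in $q \in \cL$. As $q$ tends to a gaseous slope $p$, they converge to those of the kernel of $\mu_p$.
\end{lem}

\begin{proof}
As $q \to p$, the points $\beta(q)$ approach $\cO_p$. By Cauchy's theorem, $A^\beta$ is constant on the interior of $\cO_p$. So it suffices to show that $A^\beta - A^{\beta'} \to 0$ when $\beta, \beta'$ are as in Proposition \ref{kos}(3) and tend to a point $\beta_0$ whose torus carries finitely many zeros of $P$, each with $\nabla P \ne 0$.

Near such a zero, say with $\partial_2 P \ne 0$, the integrand is a holomorphic function divided by $k_2 - \psi(k_1)$, with $\psi$ holomorphic. Remove a box around the zero, of small fixed side in $\re k_2$ and of much smaller side $\eta$ in $\re k_1$. In the box, the $k_2$-integral is a Cauchy integral along a segment whose pole stays away from the endpoints, so it is uniformly bounded. Thus the boxes contribute $O(\eta)$. Outside them the integrands converge uniformly.
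\end{proof}

\subsection{Corners and Flips}

A \emph{corner} is a triple $c = (w; b, b')$, where $b'$ follows $b$ in the counterclockwise order of the neighbors of the white vertex $w$. We draw it as an \emph{arrow} from $b$ to $b'$, inside the face between the two edges. The arrows form a connected planar graph on $B$, whose faces we call \emph{cells}. There is a counterclockwise cell for each white vertex, and a clockwise cell for each face of $\cG$. For a function $n$ on $B$, we write $\nabla n(c) = n(b') - n(b)$.

A \emph{pattern} is an assignment $\sigma$ of signs to black vertices. Set
\[
\kappa(c) = \frac{K(w, b')}{K(w, b)}, \qquad m_\sigma(c) = \mathbf{1} \big\{ \kappa(c) \sigma(b) \sigma(b') > 0 \big\},
\]
and let $m_\sigma(Q)$ be the sum of $m_\sigma$ over the arrows of a cell $Q$. We abbreviate $m_f = m_{\sgn f}$. By the sign condition on $K$, the number $m_\sigma(Q)$ is odd for each face $Q$. For a white vertex, $\deg w - m_\sigma(w)$ counts the sign changes in the cyclic sequence $K(w, b) \sigma(b)$.

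In the next lemma, $\Omega$ is either the set of all cells of a large torus $\cG_n$, or the set of cells enclosed by a simple cycle. Two patterns are \emph{equivalent} if they give the same value of $m(Q)$ for every $Q \in \Omega$. A set of black vertices is \emph{sparse} if no cell contains two of them.

\begin{lem}
\label{flips}
\begin{enumerate}
\item If two equivalent patterns $\sigma, \sigma'$ differ exactly on a sparse set $Z$, then $m_\sigma - m_{\sigma'} = \nabla n$, where $n = \pm 1$ on $Z$ and $n = 0$ elsewhere.
\item Consider a cyclic sequence of equivalent patterns, each obtained from the previous one by flipping a sparse set. If the two ends of some arrow do flip, and do so alternately, then every vertex flips.
\end{enumerate}
\end{lem}

\begin{proof}
The difference $m_\sigma - m_{\sigma'}$ is $\pm 1$ on the arrows touching $Z$ and is $0$ on the others. A cell containing $v \in Z$ has one arrow entering $v$ and one leaving it. By equivalence, the difference takes opposite values on them. Consecutive cells around $v$ share an arrow, so the difference equals $\pm \nabla \mathbf{1}_v$ on the arrows at $v$. This proves (1).

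For (2), sum the functions $n$ over the sequence. The sum has zero gradient, so it is constant. If the ends of $c$ flip alternately, then $m(c)$ switches at each of these flips. All flips of one end therefore change $m(c)$ in the same direction, and the constant is nonzero.
\end{proof}

\subsection{Plane Waves}

\begin{lem}
\label{waves}
Let $F$ be as in Proposition \ref{kos}(4). For each corner $c = (w; b, b')$, the numbers $F(b)$ and $F(b')$ are linearly independent over $\R$. After replacing $(k, F)$ by $(-\bar{k}, \bar{F})$ if necessary,
\begin{equation}
\label{angles}
\arg \big( -\kappa(c) F(b') / F(b) \big) = -\pi a(c),
\end{equation}
where $a$ is periodic, takes values in $(0, 1)$, and sums to $1$ around each face and to $\deg w - 2$ around each white vertex $w$.
\end{lem}

\begin{proof}
We begin with a count. Suppose that a pattern on $\cG_n$ has a sign change at every white vertex. Then $m(w) \le \deg w - 2$ for each $w$, while $m(Q) \ge 1$ for each face. By Euler's formula, $\sum_w (\deg w - 2)$ is the number of faces. Hence
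\begin{equation}
\label{torus}
m(w) = \deg w - 2 \quad \text{and} \quad m(Q) = 1, \qquad \text{for all $w$ and $Q$.}
\end{equation}

Suppose that $F(b)$ and $F(b')$ are dependent. Perturb $\re k$ and the arguments of the nonzero values of $F$ to rational multiples of $\pi$, preserving every collinearity between values at neighbors of a common white vertex. This is possible because the constraints are affine equations with integer coefficients in the arguments divided by $\pi$. Call the new function $F'$. At each $w$, the nonzero vectors $K(w, b'') F'(b'')$ still have a vanishing linear combination with positive coefficients.

Choose $z \ne 0$ so that $f = \re(z F')$ vanishes at $b$ and $b'$. As $k \ne -\bar{k}$, we have $\re k \notin \pi\Z^2$, and so $f$ is not identically zero. Its signs descend to a large torus $\cG_n$. At each white vertex, the numbers $K(w, b'') f(b'')$ either take both signs or all vanish. Let $Z \ne B_n$ be the zero set of $f$, and let $W_0$ consist of the white vertices with all their neighbors in $Z$.

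By Assumption \ref{brace} and Hall's theorem, $W_0$ can be matched into $Z$ while avoiding any two given vertices. Give the edges at $W_0$ generic positive weights, keeping their signs. Then the solutions on $Z$ of the equations indexed by $W_0$ can take arbitrary values at any two vertices. Hence there is a complex solution $\Psi$ whose values are pairwise independent over $\R$. Let $\sigma_\alpha$ equal $\sgn \re(e^{i\alpha} \Psi)$ on $Z$ and $\sgn f$ elsewhere. By \eqref{torus} these patterns are equivalent. As $\alpha$ makes a full turn, one vertex flips at a time, $b$ and $b'$ flip alternately, and no vertex outside $Z$ flips. This contradicts Lemma \ref{flips}.

Now define $\pi a(c) \in (0, \pi)$ as the absolute value of the argument in \eqref{angles}. Then $a(c)$ is the average over $\alpha$ of $m(c)$ for the function $\re(e^{i\alpha} F)$. The averaged inequalities and the same count give the stated sums.

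It remains to see that the arguments all have one sign. Around a face they add up to $\pi$ modulo $2\pi$, and their absolute values add up to $\pi$, so their signs agree. Around $w$, the signed angles between consecutive vectors $K(w, b) F(b)$ have absolute values $\pi(1 - a(c))$, with total $2\pi$. If their signs disagreed, their sum would be $0$, and the vectors would lie in a closed half-plane. Since these vectors add up to zero, they would be collinear, which we have excluded. As neighboring cells share an arrow, the sign is the same everywhere.
\end{proof}

Let $\Sigma$ be the set of wave vectors selected by \eqref{angles}. It is an open subset of the curve $\{ P = 0 \}$, and $q \mapsto k_q$ is a homeomorphism from $\cL$ to $\Sigma$. For $k \in \Sigma$ we write $F_k$, $a_k$, and $A_k = A^{-\im k}$, normalizing $F_k$ to equal $1$ at a fixed vertex. By the symmetry between the colors, the function $G$ in \eqref{asymptotics} vanishes nowhere.

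\subsection{The Argument Principle}

We make two modifications, after which every cell has at most three vertices.

First, we make the white vertices trivalent. If $\deg w \ge 4$, choose consecutive edges $w b_1$ and $w b_2$ that form an angle less than $\pi$. Reattach them to a new white vertex $w'$ slightly inside this angle. Join $w'$ to $w$ through a new black vertex $b^*$, with $K(w', b^*) = -1$ and $K(w, b^*) = 1$. Dimer covers correspond bijectively, with the same weights and heights. Solutions extend by $f(b^*) = K(w', b_1) f(b_1) + K(w', b_2) f(b_2)$ and $G(w') = G(w)$, and Proposition \ref{kos} persists. By Lemma \ref{waves}, the vectors $K(w, b) F(b)$ are the sides of a strictly convex polygon. Our operation cuts this polygon along a diagonal, so Lemma \ref{waves} persists as well.

The only other consequence of Assumption \ref{brace} that we use is the existence of a strictly positive periodic unit flow. It is obtained by averaging covers of $\cG_n$, since Hall's theorem places each edge in a cover, and it survives the operation above. By convexity, such flows then exist with every slope in $\cN$. From now on, all white vertices are trivalent.

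Second, we subdivide the large cells, leaving $\cG$ unchanged. Let $c_1 : b \to b'$ and $c_2 : b' \to b''$ be consecutive arrows of a clockwise cell with at least four vertices. Add two arrows $c : b \to b''$ and $\bar{c} : b'' \to b$, with
\[
\kappa(c) = -\kappa(c_1) \kappa(c_2), \quad \kappa(\bar{c}) = -\kappa(c)^{-1}, \quad a(c) = a(c_1) + a(c_2), \quad a(\bar{c}) = 1 - a(c).
\]
The cell splits into the clockwise triangle $c_1 c_2 \bar{c}$, the counterclockwise bigon $c \bar{c}$, and a smaller clockwise cell. Every pattern has $m = 1$ on the bigon and odd $m$ on the other two cells, and \eqref{angles} holds for the new arrows.

Repeating this periodically produces a graph $\cT$ on $B$ whose cells are triangles and bigons. Paths and cycles will lie in $\cT$ unless stated otherwise, and may traverse arrows in either direction. Lemma \ref{flips} applies to $\cT$. Since any two vertices of a cell are adjacent, the usual duality for triangulations holds: if the vertices have two colors, then a sufficiently wide annulus contains a surrounding cycle of the first color or a crossing of the second. The same goes for the two crossings of a rectangle. In particular, cycles and crossings can be chosen to avoid any sparse set.

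On each cell, $m_\sigma$ is $1$ or $3$. A cell with $m_\sigma = 3$ is a \emph{vortex} if it is clockwise, and a \emph{pole} if it is counterclockwise. Vortices play the role of the zeros of a holomorphic function. If $f$ vanishes nowhere, then a pole of $f$ is a white vertex where the three terms of $Kf$ have the same sign, so it cannot occur where $Kf = 0$. Let $a$ be any function on arrows with sum $1$ on each cell. Summing over the cells inside a counterclockwise simple cycle $\cC$ gives
\begin{equation}
\label{argument}
\oint_{\cC} (a - m_\sigma) = 2 \big( \# \text{vortices} - \# \text{poles} \big).
\end{equation}
Here an integral is a sum over arrows, with a minus sign for those traversed backward.

Let $F = F_k$ with $k \in \Sigma$. For a real function $f$ and an arrow $c : b \to b'$, there is a unique $u_c(f) \in \C$ such that $f = \re(u_c(f) F)$ at $b$ and $b'$. Its modulus is comparable to $R_f(c) / |F(b)|$, where
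\[
R_f(c) = \max \big\{ |f(b)|, |f(b')| \big\}.
\]
At an end $b$ with $f(b) \ne 0$, let $\theta_f(c, b) \in (-\frac{\pi}{2}, \frac{\pi}{2})$ be the argument of $u_c(f) F(b) / f(b)$. Then
\begin{equation}
\label{theta}
\theta_f(c, b) - \theta_f(c, b') = \pi \big( a_k(c) - m_f(c) \big),
\end{equation}
because the two sides agree modulo $2\pi$ by \eqref{angles}, and both lie in $(-\pi, \pi)$.

\begin{lem}
\label{winding}
Suppose that $f$ does not vanish on a path. Let $v$ be a continuous nonvanishing complex function on the path, with $|u_c(f) / v - 1| \le \frac{1}{2}$ along each of its arrows $c$. Then $\pi \int (a_k - m_f)$ differs from the increment of $\arg v$ by less than $2\pi$. They are equal if the path is closed.
\end{lem}

\begin{proof}
We have $\theta_f(c, b) = \gamma(b) + \arg(u_c(f) / v(b))$, where $\gamma(b) = \arg(v(b) F(b) / f(b))$ and all arguments are principal. Insert this into \eqref{theta}; the terms $\gamma$ telescope.
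\end{proof}

\section{Comparison of Solutions}
\label{Comparison}

This section provides our substitute for the attractive coupling of \cite{A1}. Fix a white vertex $w_0$. Constants may depend on $w_0$ and on the weighted graph.

\subsection{Splicing}

Let $f$ be a real, nowhere vanishing function on the black vertices of a simply connected region, and suppose that $f$ has no vortices. We call $f$ \emph{regular} if $Kf = 0$. We call $f$ a \emph{Green function} if $Kf = \mathbf{1}_{w_0}$ and $w_0$ is a pole.

Let $f$ and $g$ be both regular, or both Green functions. Then $m_g - m_f$ sums to zero on each cell, so there is an integer-valued \emph{relative height} $d$ with
\[
\nabla d = m_g - m_f, \qquad (-1)^d = \sgn(fg).
\]
It changes by at most $1$ along an arrow. Two Green functions have the same signs at the three neighbors of $w_0$, and we normalize $d$ to vanish there.

Let $j \in \Z$ and $\lambda > 0$ be such that $|f| \ne \lambda |g|$ on $\{ d = j \}$. The \emph{splice} $\sigma = \sigma_{j, \lambda}$ is the pattern obtained from $\sgn f$ by flipping the set
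\[
V = \big\{ d = j, \; |f| < \lambda |g| \big\}.
\]

\begin{lem}
\label{splice}
\begin{enumerate}
\item The splice has no pole where $Kf = Kg = 0$. For Green functions, $\sigma_{0, 1}$ has no pole at all.
\item Along a path whose vertices with $d = j$ all belong to $V$, we have $m_f - m_\sigma = -\nabla \sgn(d - j)$.
\end{enumerate}
\end{lem}

\begin{proof}
On a cell that meets $\{ d = j \}$ we have $|d - j| \le 1$, and so $\sigma = \sgn(f - (-1)^j \lambda g)$. On any other cell, $\sigma = \sgn f$. This gives (1). In (2), both sides vanish on an arrow that misses $\{ d = j \}$. On the remaining arrows, $\sigma = -(-1)^j \sgn g$ at both ends, so $m_f - m_\sigma = -\nabla d$.
\end{proof}

\begin{lem}
\label{rectangle}
Let $f$ and $g$ be regular on and inside a simple cycle. Divide the cycle, in counterclockwise order, into bottom, right, top, and left arcs. If $d < j$ on the bottom and $d > j$ on the top, then
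\[
\min_{\mathrm{left}} |f / g| \le \max_{\mathrm{right}} |f / g|.
\]
\end{lem}

\begin{proof}
Otherwise, splice with a generic $\lambda$ between these two numbers. By Lemma \ref{splice}(2), the right arc contributes $-2$ to $\oint (m_f - m_\sigma)$. The other arcs contribute nothing. By \eqref{argument}, $\sigma$ has a pole, contrary to Lemma \ref{splice}(1).
\end{proof}

On a disk of large radius $t$, a union bound provides $z$ with $|z| = 1$ such that $g = \re(z F_k)$ satisfies $t^{-3} |F_k| \le |g| \le |F_k|$. We call such a function a \emph{test wave}. By Lemma \ref{winding}, it is regular and $\int (a_k - m_g)$ is bounded along all paths.

\begin{lem}
\label{orientation}
Let $k \in \Sigma$, and let $k' \in \Sigma$ be close to $k$ and distinct from it. Put $L(x) = i(k' - k) \cdot x$. Then $\pi \int_b^{b'} (a_k - a_{k'}) = \im L(b' - b) + O(1)$. Moreover, $L$ and $\ell$ are orientation-preserving isomorphisms from $\R^2$ to $\C$.
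\end{lem}

\begin{proof}
The ratio $F_{k'} / F_k$ is $e^L$ times a periodic function close to $1$, so the first claim follows from \eqref{angles}. The map $\ell$ is an isomorphism by Proposition \ref{kos}(1). Since $(\partial_2 P, -\partial_1 P)$ is tangent to $\Sigma$, we have $L = z \ell + O(|z|^2)$ for some small $z \ne 0$. Thus $L$ is an isomorphism with the orientation of $\ell$.

For test waves $f$ and $g$ with wave vectors $k'$ and $k$, we have $\pi d = \im L + O(1)$ up to a constant, and $\log |f / g| = \re L + O(\log t)$. Rotate the plane so that the gradient of $\im L$ points upward. Lemma \ref{rectangle}, applied to a long horizontal rectangle, shows that $\re L$ cannot decrease to the right. Hence $L$ preserves orientation.
\end{proof}

\subsection{Maximum Principles}

From now on, $F$ denotes one fixed wave $F_k$, and $u_c$ refers to it unless another wave is specified.

\begin{lem}
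\label{maximum}
Let $f$ and $g$ be Green functions on and inside a simple cycle $\cC$ that surrounds $w_0$.
\begin{enumerate}
\item There is a vertex of $\cC$ with $d = 0$ and $|f| \le |g|$, and there is one with $d = 0$ and $|f| \ge |g|$.
\item Inside $\cC$ we have $|d| \le \max_{\cC} |d| + 1$.
\end{enumerate}
\end{lem}

\begin{proof}
Adding $\re(z F)$ to $g$, with $z$ small and generic, does not change its signs. So we may assume that $|f / g|$ is never $1$ and takes different values at adjacent vertices.

Since $f$ has a pole and no vortex, while $\sigma_{0, 1}$ has no pole, \eqref{argument} shows that they differ somewhere on $\cC$. This gives the first vertex in (1). Exchanging $f$ and $g$ gives the second.

For (2), let $j = \max_{\cC} d + 1$, which is positive by (1). The patterns $\sigma_{j, \lambda}$ agree with $\sgn f$ on $\cC$ and have $w_0$ as their only pole. They therefore have no vortices, and are equivalent. As $\lambda$ increases from $0$ to $\infty$, they change by flipping sparse subsets of $\{ d = j \}$. By Lemma \ref{flips}(1), for large $\lambda$ the difference $m_f - m_\sigma$ is the gradient of a function supported on $\{ d = j \}$. By Lemma \ref{splice}(2), it is also $-\nabla \sgn(d - j)$. As $d < j$ on $\cC$, no vertex has $d > j$. The lower bound follows by symmetry.
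\end{proof}

\begin{lem}
\label{modulus}
If $f$ is regular on and inside a simple cycle $\cC$, then each arrow $c$ inside $\cC$ satisfies
\[
\min_{\cC} |f / F| \le |u_c(f)| \le C \max_{\cC} |f / F|.
\]
\end{lem}

\begin{proof}
Consider $f_\alpha = f + \lambda \re(e^{i\alpha} F)$, with $\lambda > 0$ generic, as $\alpha$ makes a full turn. These patterns have no poles, and adjacent vertices never flip together. The ends of an arrow with $|u_c(f)| < \lambda$ flip alternately, and a vertex with $|f| > \lambda |F|$ never flips. By Lemma \ref{flips}(2), these two situations cannot both occur if all the $f_\alpha$ are free of vortices.

If $\lambda < \min_{\cC} |f / F|$, then $f_\alpha$ has the signs of $f$ on $\cC$, so it has no vortex. This gives the lower bound. If $\lambda > 2 |u_{c'}(f)|$ for all arrows $c'$ of $\cC$, then $f_\alpha$ has no vortex by Lemma \ref{winding} with $v = \lambda e^{i\alpha}$. Hence $|f| \le \lambda |F|$ inside $\cC$, which gives the upper bound.
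\end{proof}

\subsection{Liquid Green Functions}

For $k \in \Sigma$, let $g_k = A_k(\cdot, w_0)$. This function may vanish at some vertices. A \emph{resolution} of $g_k$ is a nowhere vanishing solution of $Kg = \mathbf{1}_{w_0}$ that has the sign of $g_k$ wherever $g_k \ne 0$. It is defined on a disk that we take much larger than the region under discussion. An example is $g_k + \re(z F)$, with $z$ small and generic. A \emph{straight path} is a simple path that starts at a neighbor of $w_0$ and stays within a fixed distance of the segment joining its ends.

\begin{lem}
\label{reference}
The zero set of $g_k$ is sparse, and every resolution $g$ of $g_k$ is a Green function. Locally uniformly in $k$, the integral of $a_k - m_g$ along straight paths is bounded, and $R_{g_k}(c)$ is comparable to $|F_k(b)| / |b|$ for arrows $c$ at a distant vertex $b$.
\end{lem}

\begin{proof}
Compute $u_c$ with respect to $F_k$. By \eqref{asymptotics},
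\[
u_c(g_k) = \frac{G(w_0)}{\ell(b)} \big( 1 + O(|b|^{-1}) \big).
\]
This gives the estimate on $R_{g_k}$, and it shows that the zero set is sparse far from $w_0$. Take a large cycle that avoids it. By Lemmas \ref{winding} and \ref{orientation}, the integral \eqref{argument} on this cycle equals $-2$. The only possible pole of a resolution is $w_0$. So $w_0$ is a pole, and there are no vortices.

If $g_k$ vanished at both ends of an arrow, then the resolutions $g_k + \lambda \re(e^{i\alpha} F)$, with $\lambda$ small, would contradict Lemma \ref{flips}(2). Thus the whole zero set is sparse. The bound along straight paths follows from Lemma \ref{winding} for resolutions close to $g_k$, and then from Lemma \ref{flips}(1) for all of them.
\end{proof}

\section{Proof of Theorem \ref{stability}}
\label{Reduction}

We now connect sign patterns with the dimer height function. We show that a flat boundary height produces a flat Green function, and we deduce Theorem \ref{stability} from a convergence statement for such functions.

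\subsection{The Slope of a Wave}

Let $a$ be a periodic real function on corners with sum $1$ around each white vertex and each face. It extends to $\cT$ as before. Let $\omega$ be a periodic unit flow. The medial graph of $\cG$ has a vertex for each edge of $\cG$. It has an edge from $e$ to $e'$ whenever $e'$ follows $e$ counterclockwise around a vertex. If $\angle$ denotes the Euclidean angle from $e$ to $e'$, assign to this medial edge the number
\begin{equation}
\label{medial}
\xi = \begin{cases}
1 - a(c) - \frac{1}{2} \big( \omega(e) + \omega(e') \big) - \frac{\angle}{2\pi}, & \text{at a corner $c$ of a white vertex}; \\
\frac{1}{2} \big( \omega(e) + \omega(e') \big) - \frac{\angle}{2\pi}, & \text{at a black vertex}.
\end{cases}
\end{equation}
The sum of $\xi$ around each vertex is zero. So is its sum around each face, since the angles of a $2j$-gon add up to $2\pi(j - 1)$. Hence $\xi$ has a primitive.

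Replacing $\omega$ by $\omega'$ subtracts from this primitive the average of $h_{\omega'} - h_\omega$ over the two sides of an edge. There is thus a unique $s(a) \in \R^2$ such that the primitive is bounded exactly when $\omega$ has slope $s(a)$. Comparing two functions $a$ and $a'$ gives
\begin{equation}
\label{slopes}
\int_b^{b'} (a - a') = \big( s(a') - s(a) \big) \cdot (b' - b) + O(1).
\end{equation}
By adding the gradient of a linear function to $a$, we can give $s(a)$ any prescribed value. For $k \in \Sigma$ write $s(k) = s(a_k)$. By Lemma \ref{orientation},
\begin{equation}
\label{localslope}
\pi \big( s(k') - s(k) \big) = \re(k' - k)
\end{equation}
for $k'$ near $k$. Together with Proposition \ref{kos}(1), this shows that $s : \Sigma \to \R^2$ is a local homeomorphism. We will see in Section \ref{Conclusion} that $s(k_q) = q$. For now we need less.

\begin{lem}
\label{interior}
For each $k \in \Sigma$ we have $s(k) \in \cN$.
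\end{lem}

\begin{proof}
Let $\omega$ have slope $s(k)$. It suffices to make $\omega$ strictly positive by adding a periodic function to $h_\omega$. Direct the dual edges so that they have a black vertex on their left. By linear programming duality, it is enough to check that $\omega$ has positive sum along each simple directed cycle in the dual of $\cG_1$. Let $\gamma$ be a lift of such a cycle. If $\gamma$ is closed, then the sum is the same for all unit flows, and so it is positive.

Otherwise $\gamma$ is a simple periodic curve. Push it to the left within each face, until it runs beside a periodic walk in $\cG$. One period of this walk visits $J \ge 1$ vertices of each color. A simple periodic curve has zero total turning over a period, so the angles on the right of the walk add up to $2\pi J$. Sum \eqref{medial} over these angles. The result is zero, because the primitive is periodic. The terms in $\omega$ telescope within each face, and we obtain $\sum_{e \in \gamma} \omega(e) = \sum a_k(c) > 0$, where $c$ runs over the $J$ white corners.
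\end{proof}

\subsection{From Heights to Patterns}

Fix $p \in \cN$, a strictly positive periodic unit flow $\omega$ of slope $p$, and a function $a$ with $s(a) = p$. For a Green function $f$, define
\[
\phi_f(b) = \int (a - m_f),
\]
where the integral is along a straight path ending at $b$. By \eqref{argument}, changing the straight path changes $\phi_f(b)$ by $O(1)$. By Lemma \ref{reference} and \eqref{slopes}, the height of $f$ relative to a resolution of $g_k$ satisfies
\begin{equation}
\label{dphi}
d(b) = \phi_f(b) + \big( p - s(k) \big) \cdot b + O(1),
\end{equation}
locally uniformly in $k$.

For the next two lemmas, let $M$ be a matching that covers $D_r$, with $\osc_r(M; p) \le \varepsilon r$. Here $\varepsilon$ is small and $\varepsilon r \ge 1$. Let $\Lambda$ be the subgraph induced by the ends of those edges of $M$ that lie in $D_r$.

\begin{lem}
\label{domain}
There is a subgraph $\Gamma \subseteq \Lambda$, consisting of a simple cycle $\partial\Gamma$ of $\cG$ and everything inside it, that contains $D_{(1 - C\varepsilon) r}$. Every cover of $\Lambda$ restricts to a cover of $\Gamma$. Moreover, $\Gamma$ still has a cover after the removal of any one black and any one white vertex.
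\end{lem}

\begin{proof}
Direct the edges of $\Lambda$ from white to black, and let the edges of $M$ be used in both directions. The strongly connected components are the elementary components of $\Lambda$. No cover uses an edge between two of them. Each component with more than two vertices is $2$-connected and has the stated removal property \cite[Section 4.1]{LP}.

Suppose that no directed edge leaves $U \subset \Lambda$. An edge between $U$ and $\Lambda \setminus U$ then has its black end in $U$ and is not in $M$. Starting from such an edge, follow the boundary of $U$ by a dual path that keeps $U$ on its left. We can continue through any face whose vertices all lie in $\Lambda$. Along this path, $h_M - h_\omega$ changes monotonically, by at least $\min \omega$ per step. Hence the path stops within $C\varepsilon r$ steps.

Since $\Lambda$ contains all vertices of $D_{r - C}$, such a path cannot start deeper than $C\varepsilon r$ inside $D_r$. After enlarging $C$, it follows that one component $\Gamma$ contains $D_{(1 - C\varepsilon) r}$. Its outer boundary is a simple cycle. A vertex strictly inside this cycle has all its neighbors in $D_r$, so it lies in $\Lambda$. If it were not in $\Gamma$, then either the vertices it reaches or the vertices that reach it would all lie strictly inside $\partial\Gamma$. The dual path along the boundary of that set would never stop, which is impossible.
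\end{proof}

\begin{lem}
\label{flat}
There are arbitrarily small perturbations of the weights on $\partial\Gamma$ for which $f = K_\Gamma^{-1}(\cdot, w_0)$ is a Green function. For each $k \in \Sigma$, it satisfies
\[
\max_{D_{r/2}} |\phi_f| \le C \big( \varepsilon + |s(k) - p| \big) r + C_k.
\]
\end{lem}

\begin{proof}
\emph{Nonvanishing.} The entries of $A = K_\Gamma^{-1}$ are rational functions of the weights on $\partial\Gamma$. For an edge $w' b'$ of $\partial\Gamma$,
\begin{equation}
\label{derivative}
\frac{\partial A(b, w)}{\partial K(w', b')} = -A(b, w') A(b', w).
\end{equation}
If $b'$ and $w$ both lie on $\partial\Gamma$, then removing them preserves the Kasteleyn condition. So $|A(b', w)|$ is a ratio of partition functions, and it is nonzero by Lemma \ref{domain}. The function $K_\Gamma F$ is supported on $\partial\Gamma$, and $F$ vanishes nowhere. Hence for each $b$ there is some $w' \in \partial\Gamma$ with $A(b, w') \ne 0$. By \eqref{derivative}, $A(b, w)$ is not identically zero for any $b$ and any $w \in \partial\Gamma$. In the same way, $G(w_0) \ne 0$ gives some $b' \in \partial\Gamma$ with $A(b', w_0) \ne 0$. A second use of \eqref{derivative} shows that $f$ vanishes nowhere for generic boundary weights.

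\emph{Counting.} Call a corner or a face \emph{inner} if it lies inside $\partial\Gamma$. Let $J$ be the number of inner faces. Euler's formula gives $\sum_w (\deg_\Gamma w - 2) = J - 1$. At each $w \ne w_0$, the equation $K_\Gamma f(w) = 0$ shows that $m_f$ has sum at most $\deg_\Gamma w - 2$ over the inner corners at $w$. Summing $m_f$ over all inner corners, first by faces and then by white vertices, yields
\[
J + 2 \cdot \#\text{vortices} \le J - 1 + 2 \cdot \mathbf{1} \{ \text{$w_0$ is a pole} \}.
\]
So $f$ is a Green function. The two sides differ by $1$, and hence $1 - m_f$ has sum $1$ over the inner corners at every white vertex of $\partial\Gamma$ but one.

\emph{Boundary values.} Consider an arc of $\partial\Gamma$, with total turning $\tau$. For a vertex $v$ of the arc, let $\omega_{\mathrm{in}}(v)$ be the sum of $\omega$ over the edges of $\Gamma \setminus \partial\Gamma$ at $v$. The inner angles along the arc form a medial path, so the sum of \eqref{medial} over them is $O(1)$. The terms from the edges of $\partial\Gamma$ telescope. Using the previous paragraph, we get
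\[
\sum_c \big( m_f(c) - a(c) \big) = \sum_w \omega_{\mathrm{in}}(w) - \sum_b \omega_{\mathrm{in}}(b) + O \big( 1 + |\tau| \big),
\]
where the sums run over the inner corners and the vertices of the arc. If $\omega$ is replaced by the indicator of $M$, then the difference on the right is $O(1)$, because the colors alternate and $M$ covers $\Gamma$. That difference is therefore an increment of $h_M - h_\omega$, up to sign and a bounded error. Thus the integral of $a - m_f$ along the inside of the arc is $O(\varepsilon r + |\tau|)$.

Take two rays from $w_0$ and stop each when it first meets $\partial\Gamma$. Together with an arc between their ends, they form a simple polygon, so this arc has $|\tau| \le 5\pi$. By \eqref{argument}, the values of $\phi_f$ at the two ends differ by $O(\varepsilon r)$. Now choose a cycle of $\cT$ inside $\Gamma$ that surrounds $w_0$ and stays within $O(\varepsilon r)$ of $\partial D_r$. Each of its vertices is within $O(\varepsilon r)$ of the end of its ray. So $\phi_f$ has oscillation $O(\varepsilon r)$ on this cycle. The stated bound follows from \eqref{dphi} and both parts of Lemma \ref{maximum}.
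\end{proof}

\subsection{Reduction to Flat Green Functions}
\label{Conclusion}

\begin{definition}
\label{accessible}
A slope $p \in \cN$ is \emph{accessible with limit $A$} if there is a continuous map $q \mapsto k(q) \in \Sigma$, defined on a punctured disk $\{ 0 < |q - p| \le \delta_0 \}$, such that $s(k(q)) = q$ and $A_{k(q)} \to A$ entrywise as $q \to p$.
\end{definition}

\begin{prop}
\label{key}
Let $p$ be accessible with limit $A$, and let $r_n \to \infty$. If $f_n$ is a Green function on $D_{r_n}$ and $\max |\phi_{f_n}| = o(r_n)$, then $f_n \to A(\cdot, w_0)$ pointwise.
\end{prop}

\begin{proof}[Proof of Theorem \ref{stability} Assuming Proposition \ref{key}]
First let $p$ be any slope that is accessible with a limit $A$, and let $M_n$ satisfy the remaining hypotheses of the theorem. We claim that the edge correlations of $M_n$ converge to \eqref{det} with this $A$. Condition on the edges not contained in $D_{r_n}$. It suffices to treat deterministic sequences of boundary conditions that admit a matching with $\osc_{r_n} = o(r_n)$. The conditional law restricts to the Boltzmann measure on the graph $\Gamma_n$ of Lemma \ref{domain}.

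Fix $w_0$, and choose the perturbation in Lemma \ref{flat} so small that $f_n$ is within $n^{-1}$ of the unperturbed column. Since $s(k)$ can be taken arbitrarily close to $p$, we have $\phi_{f_n} = o(r_n)$ on $D_{r_n / 2}$. By Proposition \ref{key}, $K_{\Gamma_n}^{-1} \to A$ entrywise. The claim follows from \eqref{det}.

Next we identify $s$. Let $q \in \cL$ and $q' = s(k_q)$. By Lemma \ref{interior}, $q' \in \cN$. Since $s$ is a local homeomorphism, Lemma \ref{continuity} shows that $q'$ is accessible with limit $A_{k_q}$. By the ergodic theorem, $\osc_r(M; q') = o(r)$ almost surely under $\mu_{q'}$. The claim gives $\mu_{q'} = \mu_q$, and so $s(k_q) = q$.

Finally, let $p$ be gaseous. By Lemma \ref{continuity}, the choice $k(q) = k_q$ shows that $p$ is accessible, with limit equal to the kernel of $\mu_p$. The claim now gives the theorem.
\end{proof}

\section{Proof of Proposition \ref{key}}
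\label{ProofKey}

We first show that flatness of $\phi_f$ controls the exponential growth of $f$. We then compare $f$ with the liquid Green functions and carry the comparison down to bounded scales.

Throughout, $q$ ranges over the punctured disk of Definition \ref{accessible}. We write $g_q = g_{k(q)}$ and $\beta_q = -\im k(q)$, so that $|F_{k(q)}(b)|$ is comparable to $e^{\beta_q \cdot b}$. Let $e_q$ be the unit vector whose counterclockwise rotation by a right angle points along $p - q$. A Green function $f$ is \emph{$\eta$-flat at scale $t$} if $|\phi_f| \le \eta t$ on $D_t$.

\subsection{Growth Estimates}

\begin{lem}
\label{harnack}
There are constants $\eta_0, C > 0$ with the following property. Let $f$ be regular on a disk of radius $t \ge C$, on which a primitive of $a - m_f$ has oscillation at most $\eta_0 t$. Then $\log R_f$ has oscillation at most $Ct$ on the concentric disk of radius $t / 4$.
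\end{lem}

\begin{proof}
Let $x$ be an arrow in the concentric disk of radius $t / 2$. By Lemma \ref{modulus} and duality, there are two paths that start within bounded distance of $x$ and stop on reaching distance $t / 100$ from it. The first is a \emph{high} path, on which $|f| \ge e^{-Ct} R_f(x)$. The second is a \emph{low} path, on which $|f| \le e^{Ct} R_f(x)$. The \emph{chord} of a path is the segment joining its ends.

Let $z$ be another such arrow, with $|x - z| \ge t / 10$. Let $I$ be the high chord of $x$ and $I'$ the low chord of $z$. Suppose that either $z$ is at distance at least $t / 100$ from the line of $I$, or $x$ is at such a distance from the line of $I'$. We claim that
\begin{equation}
\label{xz}
R_f(x) \le e^{Ct} R_f(z).
\end{equation}

The chords are not collinear, so some line crosses both transversally at interior points. By compactness, we can choose it at distance at least $c_0 t$ from all four ends, for an absolute constant $c_0 > 0$. Both paths then cross a strip around this line, in disjoint portions of the strip. Choose $q$ with $|q - p| = \delta_0$ so that $e_q$ points along the line from $I$ to $I'$, and let $g$ be a test wave for $k(q)$. By \eqref{slopes}, the relative height equals $(p - q) \cdot b + O(\eta_0 t + 1)$, up to a constant. For small $\eta_0$ we may apply Lemma \ref{rectangle}, with the left arc in the high path and the right arc in the low one. This gives \eqref{xz}.

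Given arrows $x$ and $y$ in the disk of radius $t / 4$, choose $z$ at distance at least $t / 10$ from both. Choose it also at distance at least $t / 100$ from the lines of the high chord of $x$ and the low chord of $y$. Then \eqref{xz} applies to both $(x, z)$ and $(z, y)$.
\end{proof}

The strict monotonicity in the next lemma is our counterpart of the strict concavity of the flux in \cite{A1}. We view $R_f$ as a function on the plane by evaluating it at a nearest arrow.

\begin{lem}
\label{growth}
Let $t_n \to \infty$, and let $f_n$ be a Green function that is $o(1)$-flat at scale $t_n$. Along a subsequence, $t_n^{-1} \log R_{f_n}(t_n y)$ converges locally uniformly on $\{ 0 < |y| < 1 \}$ to a Lipschitz function $\rho$ with $\rho(0) = 0$. For each $q$, the function $\rho(y) - \beta_q \cdot y$ is strictly increasing in the direction $e_q$.
\end{lem}

\begin{proof}
Write $\rho_n$ for the rescaled function. Fix a closed disk of radius $\varrho$ within the punctured unit disk. By Lemma \ref{harnack}, for large $n$ the oscillation of $\rho_n$ on the concentric disk of radius $\varrho / 4$ is at most $C\varrho$.

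Now consider an annulus of large bounded width and radius $\varrho t_n$. The vertices where $|f_n|$ is less than the minimum of $R_{f_n}$ over the annulus form a sparse set. Choose a cycle that avoids them, and apply Lemma \ref{maximum}(1) with a resolution close to a fixed $g_q$. This gives $\min_{|y| = \varrho} \rho_n \le C\varrho + o(1)$. Exchanging the roles of the two functions and using Lemma \ref{reference} gives $\max_{|y| = \varrho} \rho_n \ge -C\varrho - o(1)$. These bounds imply the convergence, the Lipschitz property, and $\rho(0) = 0$.

Next, apply Lemma \ref{rectangle} to $f_n$ and a test wave for $k(q)$. Use a macroscopic rectangle parallel to $e_q$ that misses the origin, and choose its left arc to avoid the sparse set of small values of $f_n$, as above. Let $n$ tend to $\infty$ and then let the width tend to $0$. This shows that $\rho(y) - \beta_q \cdot y$ is nondecreasing in the direction $e_q$, and by continuity this also holds on the line through the origin.

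Finally, take $q'$ close to $q$ on the segment from $q$ to $p$, so that $e_{q'} = e_q$. By Lemma \ref{orientation} and \eqref{localslope}, the map
\[
y \mapsto (\beta_{q'} - \beta_q) \cdot y + i\pi (q' - q) \cdot y
\]
is an orientation-preserving isomorphism. Hence $(\beta_{q'} - \beta_q) \cdot e_q > 0$. So monotonicity for $q'$ implies strict monotonicity for $q$.
\end{proof}

\subsection{Comparison With the Liquid Phases}

Let $f$ be a Green function. At a vertex $b$ with $g_q(b) \ne 0$, let $d_q(b)$ be the height of $f$ relative to a resolution of $g_q$. By Lemmas \ref{flips}(1) and \ref{reference}, this does not depend on the resolution. It is locally constant in $q$, since for $q'$ near $q$ a resolution of $g_{q'}$ is also one of $g_q$.

Every arrow $c$ has an end $b$ with $g_q(b) \ne 0$. Define
\[
Z_q(c) = \log \bigg| \frac{u_c(f)}{u_c(g_q)} \bigg| + i \big( \pi d_q(b) + \theta_f(c, b) - \theta_{g_q}(c, b) \big).
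\]
By \eqref{theta}, this does not depend on the choice of $b$. Thus $Z_q(c)$ is a logarithm of $u_c(f) / u_c(g_q)$ that is continuous in $q$. It vanishes exactly when $f = g_q$ and $d_q = 0$ at both ends of $c$. In the setting of Lemma \ref{growth}, it follows from \eqref{dphi} and Lemma \ref{reference} that
\begin{equation}
\label{zlimit}
t_n^{-1} Z_q(t_n y) \longrightarrow \rho(y) - \beta_q \cdot y + i\pi (p - q) \cdot y,
\end{equation}
locally uniformly in $q$ and in $0 < |y| < 1$.

The first lemma below draws a microscopic conclusion from macroscopic flatness.

\begin{lem}
\label{nocontact}
For each $\delta \in (0, \delta_0)$ there are $\eta, t_0 > 0$ with the following property. If $f$ is $\eta$-flat at a scale $t \ge t_0$, then $Z_q(c) \ne 0$ for all arrows $c$ in $D_{t/4}$ and all $q$ with $\delta \le |q - p| \le \delta_0$.
\end{lem}

\begin{proof}
Otherwise, there is a sequence as in Lemma \ref{growth} with $Z_{q_n}(c_n) = 0$ and $q_n \to q$. Fix a large $n$, and write $f$, $g$, $t$, $c$ for $f_n$, $g_{q_n}$, $t_n$, $c_n$. Picture $e_q$ as pointing to the right, so that $p - q$ points upward.

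Let $U_+$ and $U_-$ be disks centered at $t e_q / 3$ and $-t e_q / 3$, whose radius is a small fixed multiple of $t$. By Lemmas \ref{growth} and \ref{reference},
\[
\min_{U_+} R_f > \max_{U_+} R_g, \qquad \min_{U_-} R_g > \max_{U_-} R_f.
\]
So the vertices of $U_+$ with $|f| \le |g|$ and those of $U_-$ with $|g| \le |f|$ form a sparse set. Choose a counterclockwise cycle $\cC$ that avoids this set, surrounds the origin, and stays within bounded distance of the circle of radius $t / 3$.

For very small $\lambda > 0$ and all but finitely many $\alpha$, the function $g + \lambda \re(e^{i\alpha} F)$ is a resolution of $g$ that nowhere equals $f$. Let $\sigma_\alpha$ be the splice $\sigma_{0, 1}$ of $f$ with this resolution. By \eqref{dphi}, on the part of $\cC$ outside $U_\pm$ the relative height $d$ is positive above the horizontal axis and negative below it. Hence $\sigma_\alpha = \sgn f$ on $\cC$ outside $U_-$. Within $U_-$, Lemma \ref{splice}(2) applies. Counted with signs, $\cC$ passes once through $U_-$ from top to bottom, and so
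\[
\oint_{\cC} (m_f - m_{\sigma_\alpha}) = 2.
\]
Since $f$ has one pole and no vortex, \eqref{argument} shows that $\sigma_\alpha$ has as many vortices as poles inside $\cC$. By Lemma \ref{splice}(1), it has neither. Thus the patterns $\sigma_\alpha$ are all equivalent.

As $\alpha$ makes a full turn, the only vertices that flip are those with $f = g$ and $d = 0$. They flip when $\re(e^{i\alpha} F)$ changes sign, so adjacent ones never flip together. Since $Z_{q_n}(c) = 0$, the ends of $c$ flip alternately. The vertices of $\cC \cap U_+$ never flip. This contradicts Lemma \ref{flips}(2).
\end{proof}

\begin{lem}
\label{loop}
There are $\eta_1, t_1 > 0$ with the following property. Suppose that $f$ is $\eta_1$-flat at a scale $t \ge t_1$, and that $c$ is an arrow with $t / 8 \le |c| \le t / 4$. Then $Z_q(c)$ has nonzero winding number about $0$ as $q$ runs around the circle $|q - p| = \delta_0$.
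\end{lem}

\begin{proof}
By compactness, it suffices to check this for the limit in \eqref{zlimit}. Its imaginary part vanishes at exactly two points of the circle, namely those where $e_q = \pm y / |y|$, and it changes sign at both. By Lemma \ref{growth}, the real part is positive at the first point and negative at the second. So the winding number is $\pm 1$.
\end{proof}

\subsection{Descent to Bounded Scales}

\begin{proof}[Proof of Proposition \ref{key}]
Fix $\delta < \min \{ \delta_0, \eta_1 / 100 \}$, and let $n$ be large. By Lemma \ref{nocontact} at scale $r_n$,
\begin{equation}
\label{nonzero}
Z_q(c) \ne 0 \qquad \text{whenever $c$ is in $D_{r_n / 4}$ and $\delta \le |q - p| \le \delta_0$.}
\end{equation}

Suppose that $f_n$ is $\eta_1$-flat at a scale $t \in [t_1, r_n]$, and let $t / 8 \le |c| \le t / 4$. By Lemma \ref{loop} and \eqref{nonzero}, $Z_q(c)$ also winds about $0$ on the smaller circle $|q - p| = \delta$. Its imaginary part therefore vanishes somewhere on that circle, and \eqref{dphi} gives $|\phi_{f_n}| \le \delta t + C_\delta$ at $c$.

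Apply Lemma \ref{maximum}(2) to a cycle in this annulus, with a resolution of any $g_q$ for which $|q - p| = \delta$. Using \eqref{dphi} twice more, we find that
\[
|\phi_{f_n}| \le 3\delta t + C_\delta \qquad \text{on $D_{t/8}$.}
\]
Hence $f_n$ is $\eta_1$-flat at scale $t / 8$, provided that $t$ is at least some constant $t_2 \ge t_1$. For large $n$, the function $f_n$ is $\eta_1$-flat at all scales in $[r_n / 8, r_n]$. By induction, it is $\eta_1$-flat at all scales in $[t_2, r_n]$.

Now fix an arrow $c$ with $|c| \ge t_2$, and let $\mathbb{D} \subset \C$ be any closed disk centered at $u_c(A(\cdot, w_0))$. By accessibility, there is $\delta' \in (0, \delta_0)$ such that $u_c(g_q) \in \mathbb{D}$ whenever $|q - p| = \delta'$. For large $n$, \eqref{nonzero} holds with $\delta'$ in place of $\delta$. By Lemma \ref{loop} at scale $5|c|$, the function $Z_q(c)$ winds about $0$ on this circle.

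Fix a value of $\log u_c(f_n)$. The closed curve $q \mapsto \log u_c(f_n) - Z_q(c)$ winds about that value, and its exponential lies in $\mathbb{D}$. If $u_c(f_n)$ were outside $\mathbb{D}$, we could join it to infinity in $\C \setminus (\mathbb{D} \cup \{ 0 \})$. The logarithm of this path would reach infinity without meeting the curve, which is impossible. So $u_c(f_n) \in \mathbb{D}$ for large $n$. As $\mathbb{D}$ was arbitrary, $v_n = f_n - A(\cdot, w_0)$ tends to zero at every vertex outside a fixed bounded set.

It remains to treat that set. Let $D$ be a fixed disk that contains it with a wide margin. Since $K v_n = 0$, the function $K(v_n \mathbf{1}_D)$ is supported near $\partial D$ and involves only the values of $v_n$ there. It therefore tends to zero. For any $k \in \Sigma$ we have $v_n \mathbf{1}_D = A_k K (v_n \mathbf{1}_D)$, so $v_n$ tends to zero on $D$ as well.
\end{proof}

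\end{document}
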